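# Branch points of the two-phase membrane problem are generically simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $n\ge2$ and for an open dense set of smooth boundary data, the branch points of the two-phase membrane problem form a closed $C^{1,\alpha}$ manifold of codimension two, along which one interface splits into the two faces of a dead core. In dimensions $n\le4$ this completes the description of the generic free boundary.

## 1. Introduction

The two-phase membrane problem, or two-phase obstacle problem, models an elastic membrane that is pulled towards a plane from both sides. Fix constants $\lambda_\pm>0$ and a bounded smooth domain $\Omega\subset\mathbb R^n$, $n\ge2$. The equilibrium with boundary values $g$ is the unique solution $u=u_g$ of
$$\Delta u=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega. \tag{1.1}$$
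It is one of the model free boundary problems of [PSU].

The free boundary $\partial\{u>0\}\cup\partial\{u<0\}$ contains points of three kinds.

- The set $\Gamma_*(u)=\{u=0,\ \nabla u\ne0\}$ is a smooth hypersurface [PSU].
- Near a *one-phase point* $u$ has a sign, and a multiple of $u$ solves the classical obstacle problem. There the free boundary is smooth outside a set $\Sigma(u)$ of singular points [Caf].
- The remaining points are the *branch points*,
$$\Gamma_0(u)=\partial\{u>0\}\cap\partial\{u<0\}\cap\{\nabla u=0\}.$$

After the work of Weiss [W] and Uraltseva [U] on the regularity of $u$, Shahgholian, Uraltseva and Weiss [SUW1] showed that every blow-up at a branch point has the form
$$h_\nu(x)=\tfrac{\lambda_+}2\big((x\cdot\nu)^+\big)^2-\tfrac{\lambda_-}2\big((x\cdot\nu)^-\big)^2,\qquad \nu\in\mathbb S^{n-1}.$$
Near such a point the free boundary is the union of two $C^1$ graphs, which need not be $C^{1,\mathrm{Dini}}$ [SW, SUW2].

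These theorems do not say how the two graphs separate, or whether they separate at all. For instance, $h_\nu$ has a hyperplane of branch points and no bifurcation. Shahgholian and Weiss [SW, Section 1] justify the name "branch point" by remarking, without proof, that a bifurcation should occur there generically. As far as we know, the following question has remained open even in the plane:

*For generic boundary data, does the free boundary bifurcate at every branch point, and what is the structure of $\Gamma_0$?*

For one-phase singular points, the corresponding question is Schaeffer's conjecture [Sch]. It was proved for $n\le4$ in [FRS] and for $n=5,6$ in the preprints [K, H]. Branch points differ in two ways. They cannot be perturbed away (Remark 7.2), and they all have the same blow-up, so the blow-up does not identify the unstable ones. Related questions on branching are studied in [SY] for three membranes and in [DSV, FSV] for the two-phase Bernoulli problem.

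We write $x=(x',x_n)$ and $x'=(x_1,x'')$.

**Definition 1.1.** A branch point $y$ is *simple* if there are orthonormal coordinates centered at $y$, a neighborhood $U'\times(-\rho,\rho)$ of the origin, Lipschitz functions $F^-\le F^+$ on $U'$, and a function $\gamma(x'')$ such that the following hold in this neighborhood.

1. $\{u>0\}=\{x_n>F^+(x')\}$ and $\{u<0\}=\{x_n<F^-(x')\}$.
2. If $x_1>\gamma(x'')$, then $F^-(x')<F^+(x')$.
3. If $x_1<\gamma(x'')$, then $F^-(x')=F^+(x')$ and $(x',F^+(x'))\in\Gamma_*$.
4. $\Gamma_0=\{x_1=\gamma(x''),\ x_n=F^+(x')\}$, and the functions $\gamma$ and $x''\mapsto F^+(\gamma(x''),x'')$ are $C^{1,\alpha}$ for every $\alpha<1$.

Our main result is the following.

**Theorem 1.2.** *Let $n\ge2$. There is an open dense set $\mathcal G\subset C^\infty(\partial\Omega)$ such that, for every $g\in\mathcal G$, the set $\Gamma_0(u_g)$ is compact and all its points are simple.*

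*In particular, $\Gamma_0(u_g)$ is a (possibly empty) closed $(n-2)$-dimensional manifold of class $C^{1,\alpha}$ for all $\alpha<1$. It is a finite set if $n=2$.*

Combined with [FRS], this describes the whole free boundary in low dimensions.

**Corollary 1.3.** *If $n\le4$, one can choose $\mathcal G$ so that also $\Sigma(u_g)=\emptyset$. The free boundary then consists of smooth hypersurfaces that meet in threes along $\Gamma_0(u_g)$.*

For $n\ge5$ we prove nothing new about one-phase singular points. We also do not address higher regularity of $\Gamma_0$.

### 1.1. Strategy of the proof

Set
$$\|w\|_r=\Big(\frac1{|B_r|}\int_{B_r}w^2\Big)^{1/2}.$$
We call $y\in\Gamma_0(u)$ *degenerate, with direction $\nu$,* if
$$\|u(y+\cdot)-h_\nu\|_r=O(r^{5/2})\quad\text{as }r\to0. \tag{1.2}$$
If no such $\nu$ exists, we call $y$ *nondegenerate*. The first half of the proof applies to every solution.

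**Theorem 1.4.** *Every nondegenerate branch point is simple.*

The second half shows that degenerate points occur only in codimension one (Proposition 7.1).

Both halves use one observation. Near a branch point, the difference of two solutions is close to a function that is harmonic in two half-spaces and vanishes on their common boundary. Such functions have $2$ modes of degree one and $2(n-1)$ modes of degree two. By a three-ball inequality, if the low modes dominate at one scale, then they dominate at all smaller scales.

We construct a $2n$-parameter family of boundary data, not required to be monotone, that excites all these modes. Suppose two members of the family have degenerate points. After aligning the points and their directions, the difference of the two solutions decays too fast for the low modes to dominate. It follows that the $2n$ parameters are a Lipschitz function of the pair $(y,\nu)$, which ranges in a manifold of dimension $2n-1$.

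Several of the tools come from earlier work. Estimates of this "cleaning" type originate in [FRS], and three-ball inequalities in blow-up analysis go back to Simon [Si]. Székelyhidi [Sz] applies them to differences of mean curvature flows to remove degenerate neck pinches. Colombo and Figalli [CF] obtain transversal boundary perturbations in the Stefan problem by Runge approximation for the linearized equation, using the zero capacity of the singular set. Section 5 adapts that technique to (1.1).

### 1.2. Structure of the paper

Section 2 recalls known results, and Section 3 proves the three-ball inequality. Theorem 1.4 is proved in Section 4. Section 5 treats the linearized problem, and Section 6 constructs the perturbations and proves the cleaning estimate. The main results follow in Section 7.

## 2. Preliminary results

By a *solution* we mean a solution of the equation in (1.1) in some open set. We write $h=h_{\mathbf e_n}$ and $u_{y,r}=r^{-2}u(y+r\,\cdot)$.

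### 2.1. Classical estimates

Let $w=u-\tilde u$ be the difference of two solutions. Since the right-hand side of (1.1) is nondecreasing in $u$, we have $w\Delta w\ge0$, and $w^\pm$ are subharmonic. This gives the comparison principle, the bound $\|u_g-u_{\tilde g}\|_\infty\le\|g-\tilde g\|_\infty$, and
$$\sup_{B_s}w^2+\int_{B_s}\big(|\nabla w|^2+w\Delta w\big)\le C_s\|w\|_1^2\qquad(s<1). \tag{2.1}$$
Taking difference quotients, the bounds on $w$ and $\nabla w$ also hold for $w=\partial_vu$.

Solutions satisfy interior $C^{1,1}$ estimates [U]. They also satisfy the growth bound [PSU]
$$\sup_{B_r(y)}(\pm u)\ge\frac{\lambda_\pm}{2n}r^2\qquad\text{if }y\in\overline{\{\pm u>0\}}. \tag{2.2}$$
Hence, if solutions $u_j$ converge locally uniformly to $u$, then $u$ is a solution and the convergence holds in $C^1_{\rm loc}$. Limits of branch points of $u_j$ are branch points of $u$. If $u\ge0$ (or $u\le0$) near a point, the same holds for $u_j$ in a smaller neighborhood when $j$ is large.

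### 2.2. The free boundary near a branch point

We use two theorems of Shahgholian, Uraltseva and Weiss; see also [PSU].

**Theorem 2.1.** *(a)* [SUW1] *If $u$ is a solution in $\mathbb R^n$ with bounded Hessian and $0\in\Gamma_0(u)$, then $u=h_\nu$ for some $\nu$.*

*(b)* [SUW2] *For each $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. If $u$ is a solution with $|u-h|\le\delta$ in $B_2$, then $\partial_vu\ge0$ in $B_{1/2}$ for all unit vectors $v$ with $v_n\ge\varepsilon$.*

**Lemma 2.2.** *Let $y_0\in\Gamma_0(u)$. After a rotation, $u_{y_0,r}\to h$ locally uniformly as $r\to0$. Given $\eta>0$, there is $r_0>0$ such that every solution $\tilde u$ that is sufficiently close to $u$, uniformly on a fixed ball around $y_0$, satisfies:*

1. *$|\tilde u_{y,r}-h|\le\eta$ in $B_4$, for all $y\in\Gamma_0(\tilde u)\cap B_{r_0}(y_0)$ and $r\le r_0$;*
2. *$\partial_v\tilde u\ge0$ in $B_{4r_0}(y_0)$, for all unit vectors $v$ with $v_n\ge\eta$.*

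*Moreover, $\min_\nu\|\tilde u_{y,r}-h_\nu\|_{L^\infty(B_4)}\to0$ as $r\to0$, uniformly in such $\tilde u$ and $y$.*

*Proof.* The last assertion follows by compactness from the $C^{1,1}$ estimate, (2.2) and Theorem 2.1(a).

Rotate so that $u_{y_0,r_j}\to h$ along some sequence $r_j\to0$. Given $\varepsilon>0$, apply Theorem 2.1(b) to $\tilde u_{y_0,r_j}$, with $j$ large and $\tilde u$ close to $u$. It shows that $\tilde u$ is nondecreasing in every unit direction $v$ with $v_n\ge\varepsilon$, in a fixed ball around $y_0$.

The function $h_\nu$ is nondecreasing in the direction $v$ only if $v\cdot\nu\ge0$. Hence, for small $r$, the minimizing directions in the last assertion satisfy $|\nu-\mathbf e_n|\le C\varepsilon$. Since $\varepsilon$ is arbitrary, all the claims follow. ∎

By (2), the two phases of $u$ near $y_0$ are as in Definition 1.1(1), with functions $F^\pm$ of small Lipschitz constant whose graphs pass through $y_0$. Also by (2), the set $\{\tilde u=0\}$ contains a small cone at each one-phase point near $y_0$. Therefore
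$$\Sigma(\tilde u)\cap B_{r_0}(y_0)=\emptyset. \tag{2.3}$$

### 2.3. One-phase singular points

We recall [FRS, Theorem 1.1]. Let $u^t\ge0$ be a continuous nondecreasing family of solutions of $\Delta u=\chi_{\{u>0\}}$ in a ball $B$. Assume that, for each $t$ and each compact $K\subset\partial B\cap\{u^t>0\}$, there is $c>0$ with $u^{t'}-u^t\ge c(t'-t)$ on $K$ for all $t'>t$. Then the singular set of $u^t$ is $\mathcal H^{n-4}$-null for a.e. $t$. For $n\le4$ this means that it is empty.

**Lemma 2.3.** *For every $g\in C^\infty(\partial\Omega)$ we have $\mathcal H^{n-4}(\Sigma(u_{g+t}))=0$ for a.e. $t$.*

*Proof.* Write $u^t=u_{g+t}$. For $t'>t$, the function $u^{t'}-u^t$ is nonnegative, harmonic in $\{u^t>0\}$, and equal to $t'-t$ on $\partial\Omega$.

By the maximum principle, each component of $\{u^t>0\}$ reaches a relatively open part of $\partial\Omega$ on which $g+t>0$. Comparison with the harmonic measure of that part gives $u^{t'}-u^t\ge c(t'-t)$ on compact subsets of $\{u^t>0\}$.

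So the theorem above applies to $u^t/\lambda_+$ on every ball $B\Subset\Omega$ and interval $I$ such that $u^t\ge0$ in $\overline B$ for $t\in I$. By (2.2), countably many sets $B\times I$ cover all pairs $(x,t)$ for which $x$ is a one-phase point of $\partial\{u^t>0\}$. For the negative phase, apply the same argument to $-u^{-t}$. ∎

## 3. Decay of differences of solutions

We call a function in $H^1_{\rm loc}$ *split harmonic* if it is harmonic outside $\{x_n=0\}$ and has zero trace on this hyperplane. Let $H_k$ be the space of $k$-homogeneous split harmonic functions. Then
$$H_1=\operatorname{span}\{x_n^+,x_n^-\},\qquad H_2=\{x_n^+\,\xi^+\!\cdot x'+x_n^-\,\xi^-\!\cdot x':\ \xi^\pm\in\mathbb R^{n-1}\}.$$
By odd reflection in each half-ball, a split harmonic $w\in L^2(B_1)$ has an orthogonal expansion
$$w=\sum_{k\ge1}w_k,\quad w_k\in H_k,\qquad \|w\|_r^2=\sum_{k\ge1}r^{2k}\|w_k\|_1^2\quad(r\le1). \tag{3.1}$$

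Let $\mathcal J_\eta$ be the closure in $L^2(B_1)$ of the set of functions $c(u-\tilde u)$, where $c\in\mathbb R$ and $u,\tilde u$ are solutions with $|u-h|\le\eta$ and $|\tilde u-h|\le\eta$ in $B_1$. Note that $\partial_vu\in\mathcal J_\eta$ if $|u-h|\le\eta/2$ in $B_2$.

**Lemma 3.1.** *Let $\eta_j\to0$, and let $w_j\in\mathcal J_{\eta_j}$ be bounded in $L^2(B_1)$. Then a subsequence converges to a split harmonic function, weakly in $L^2(B_1)$ and in $H^1_{\rm loc}(B_1)$, and strongly in $L^2_{\rm loc}(B_1)$.*

*Proof.* By approximation we may assume $w_j=c_j(u_j-\tilde u_j)$. The convergence follows from (2.1). The limit $w$ is harmonic where $x_n\neq0$, because there $u_j$ and $\tilde u_j$ eventually have the same strict sign. It remains to compute the trace.

Fix a ball $B'\subset\mathbb R^{n-1}$ with $B'\times\{0\}\Subset B_1$, and a small $\delta>0$. For large $j$, both solutions are positive on $B'\times\{\delta\}$, negative on $B'\times\{-\delta\}$, and have gradient at most $C\delta$ in between.

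Given $x'\in B'$, let $m$ be the minimum of $|u_j-\tilde u_j|$ on $\{x'\}\times[-\delta,\delta]$. Suppose that $m>0$, say with $u_j>\tilde u_j$. At the highest zero of $u_j$ on this segment we have $\tilde u_j\le-m$. Just above that zero there is thus an interval of length at least $m/(C\delta)$ on which $u_j>0>\tilde u_j$. On this interval $\Delta(u_j-\tilde u_j)=\lambda_++\lambda_-$. Hence, for a.e. $x'$,
$$c_j^2m^2\le C\delta\int_{-\delta}^\delta w_j\Delta w_j\,dx_n,$$
which is also true if $m=0$. Therefore
$$w_j(x',0)^2\le2c_j^2m^2+4\delta\int_{-\delta}^\delta|\partial_nw_j|^2\,dx_n\le C\delta\int_{-\delta}^\delta\big(w_j\Delta w_j+|\nabla w_j|^2\big)\,dx_n .$$
Integrating in $x'$ and using (2.1), we get $\int_{B'}w(x',0)^2\le C\delta$. Since $\delta$ is arbitrary, the trace vanishes. ∎

**Lemma 3.2.** *Let $\mu>1$ be a non-integer. There is $\eta=\eta(\mu)>0$ such that every $w\in\mathcal J_\eta$ satisfies the following.*

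1. *If $\|w\|_{1/4}\le2^{-\mu}\|w\|_{1/2}$, then $\|w\|_{1/2}\le2^{-\mu}\|w\|_1$.*
2. *$\|w\|_{1/2}\le\frac23\|w\|_1$.*
3. *If $\mu<2$ and $w\perp H_1$ in $L^2(B_1)$, then $\|w\|_{1/2}\le2^{-\mu}\|w\|_1$.*

*Proof.* Suppose that (1) fails along a sequence $\eta_j\to0$, and normalize so that $\|w_j\|_{1/2}=1$. Lemma 3.1 gives a split harmonic $w$ with
$$\|w\|_{1/2}=1,\qquad\|w\|_1\le2^\mu,\qquad\|w\|_{1/4}\le2^{-\mu}.$$
Using the expansion (3.1), set $a_k=4^{-k}\|w_k\|_1^2$. Then
$$\sum_ka_k=1,\qquad\sum_ka_k\big(4^{k-\mu}+4^{\mu-k}\big)\le2. \tag{3.2}$$
This is impossible, since $\mu\notin\mathbb Z$.

For (2) and (3), normalize so that $\|w_j\|_1=1$. By (3.1), the limit satisfies $\|w\|_{1/2}\le\frac12$, and $\|w\|_{1/2}\le\frac14$ if $w\perp H_1$. ∎

**Corollary 3.3.** *Let $\mu,\eta$ be as above. Assume that $w(r\,\cdot)\in\mathcal J_\eta$ for all $r\le r_0$, and that $\|w\|_r=o(r^\mu)$. Then, for all $r\le r_0$,*
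$$\|w\|_{r/2}\le2^{-\mu}\|w\|_r\qquad\text{and}\qquad\|w\|_r\le C(r/r_0)^\mu\|w\|_{r_0}.$$

*Proof.* If the first inequality failed at some $r$, it would fail at $2^{-k}r$ for every $k$, by Lemma 3.2(1). This contradicts $\|w\|_r=o(r^\mu)$. The second inequality follows by iteration. ∎

## 4. The free boundary near nondegenerate points

### 4.1. The second blow-up

Define
$$E(y,r)=\min_\nu\|u_{y,r}-h_\nu\|_1,$$
and let $\nu(y,r)$ be a minimizer. The norm $\|h_\nu-h_{\nu'}\|_1$ is comparable to $|\nu-\nu'|$. Consequently
$$E(y,s)+|\nu(y,s)-\nu(y,r)|\le CE(y,r)\qquad\text{for }r/2\le s\le r. \tag{4.1}$$
Summing over dyadic scales, we see that a branch point $y$ is degenerate if and only if $E(y,r)=O(r^{1/2})$. It suffices to check this along one dyadic sequence.

The tangent space to $\{h_\nu\}$ at $h$ is
$$\mathcal R=\{(\lambda_+x_n^++\lambda_-x_n^-)\,\xi\cdot x':\ \xi\in\mathbb R^{n-1}\}\subset H_2 .$$

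**Lemma 4.1.** *There is $\eta>0$ such that the following holds for $\theta=\pm\frac12$ and every solution with $|u-h|\le\eta$ in $B_1$. If $E(0,\frac12)>2^{-\theta}E(0,1)$, then $E(0,\frac14)>2^{-\theta}E(0,\frac12)$.*

*Proof.* Otherwise there are counterexamples $u_j\to h$. After small rotations we may assume $\nu(0,\frac12)=\mathbf e_n$. Put $t_j=E(0,\frac12)>0$. By (4.1), the directions $\nu(0,1)$ and $\nu(0,\frac14)$ lie within $Ct_j$ of $\mathbf e_n$.

Thus $(u_j-h)/t_j$ is bounded in $L^2(B_1)$, and by Lemma 3.1 a subsequence converges to a split harmonic $w$. The function $d(r)=r^{-2}\min_{p\in\mathcal R}\|w-p\|_r$ satisfies
$$d(\tfrac12)=1,\qquad d(1)\le2^\theta,\qquad d(\tfrac14)\le2^{-\theta}.$$
By (3.1), $d(r)^2=\sum_kc_kr^{2k-4}$ with $c_k\ge0$. So (3.2) holds with $\mu=2+\theta$ and $a_k=4^{2-k}c_k$, a contradiction. ∎

**Proposition 4.2.** *Let $y_0$ be a nondegenerate branch point of $u$. There is $r_1>0$ such that, setting $D=\{2^{-k}r_1:k\ge1\}$, the following hold for all solutions $\tilde u$ close enough to $u$ and all $y\in\Gamma_0(\tilde u)$ close enough to $y_0$. Here $E$ refers to $\tilde u$.*

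1. *For every $\tau>0$ there is $c_\tau>0$, independent of $\tilde u$ and $y$, such that $E(y,r)\ge c_\tau r^\tau$ for $r\in D$. In particular, $y$ is nondegenerate.*
2. *Take any sequence of such pairs $(\tilde u,y)$ and radii $r\in D$ with $r\to0$. Then, along a subsequence and in suitably rotated coordinates,*
$$\frac{\tilde u_{y,r}-h}{E(y,r)}\longrightarrow q=c_0(\lambda_-x_n^+-\lambda_+x_n^-)\,x_1, \tag{4.2}$$
*weakly in $H^1_{\rm loc}(\mathbb R^n)$ and strongly in $L^2_{\rm loc}(\mathbb R^n)$. The constant $c_0>0$ is determined by $\|q\|_1=1$.*

*Proof.* By Lemma 2.2, we can apply Lemma 4.1 to $\tilde u_{y,r}$ for all $r\le r_0$. If $E(y,r/2)>2^{1/2}E(y,r)$ for some $r\le r_0$, iterating with $\theta=-\frac12$ would make $E(y,\cdot)$ unbounded. So this does not happen.

Since $y_0$ is nondegenerate, there is $r_1\le r_0$ at which $E(y_0,r_1/2)>2^{-1/2}E(y_0,r_1)$ for the solution $u$. This strict inequality persists for nearby $(\tilde u,y)$, with $E(y,r_1/2)$ bounded below. Iterating with $\theta=\frac12$, we obtain
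$$2^{-1/2}E(y,r)<E(y,r/2)\le2^{1/2}E(y,r)\qquad\text{for }r\in D. \tag{4.3}$$

Now take a sequence as in (2), and rotate so that $\nu(y,r)=\mathbf e_n$. By (4.1) and (4.3),
$$\|\tilde u_{y,r}-h\|_R\le C\max\{R^{3/2},R^{5/2}\}\,E(y,r)\qquad\text{whenever }Rr\in D .$$
Also $E(y,r)\to0$, by Lemma 2.2. Applying Lemma 3.1 on every ball, we find that a subsequence of the quotients in (4.2) converges to a split harmonic $q$ on $\mathbb R^n$, with $\|q\|_1=1$.

The growth bound and (3.1) force $q\in H_2$. The minimality of $\nu(y,r)$ gives $q\perp\mathcal R$, that is, $\lambda_+\xi^++\lambda_-\xi^-=0$. An orthogonal change of the variables $x'$ now yields (4.2).

Along this subsequence,
$$\frac{E(y,r/2)}{E(y,r)}\longrightarrow4\min_{p\in\mathcal R}\|q-p\|_{1/2}=1.$$
Since the sequence was arbitrary, the ratio tends to $1$ as $r\to0$, uniformly in $(\tilde u,y)$. Together with (4.3), this proves (1). ∎

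### 4.2. Proof of Theorem 1.4

Let $y_0$ be nondegenerate, and choose coordinates as in Lemma 2.2. Fix $\tau\in(0,\frac12)$, and set $\mu=2-\tau$ and $\alpha=1-2\tau$. Take $\eta=\eta(\mu)$ from Lemma 3.2, and let $r_0$ be given by Lemma 2.2 for $\eta/2$.

Below, $y$ and $z$ are branch points of $u$ close to $y_0$, and
$$N_{y,r}(v)=\|\partial_vu(y+\cdot)\|_r .$$

**Step 1.** *There is a subspace $T(y)$ of dimension $n-2$ such that*
$$N_{y,r}(v)\le Cr^\mu|v|\qquad\text{for }v\in T(y),\ r\le r_0. \tag{4.4}$$

Let $s_k=2^{-k}r_0$. Since $\dim H_1=2$, there is an $(n-2)$-dimensional space $T_k$ of vectors $v$ with $\partial_vu_{y,s_k}\perp H_1$ in $L^2(B_1)$.

For $v\in T_k$, Lemma 3.2(3) gives $N_{y,s_{k+1}}(v)\le2^{-\mu}N_{y,s_k}(v)$. By Lemma 3.2(1), the same inequality holds at all larger dyadic scales. So (4.4) holds for $v\in T_k$ and $r\ge s_k$, with $C$ independent of $k$. We take for $T(y)$ a limit of the spaces $T_k$.

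**Step 2.** *For all small $r$ and all unit vectors $v$,*
$$\operatorname{dist}(v,T(y))\le Cr^{-1-\tau}\big(N_{y,r}(v)+r^\mu\big). \tag{4.5}$$

It suffices to consider $r\in D$. Take any sequence $(y,r)$ with $r\to0$, use the coordinates of (4.2), and write $E=E(y,r)$. Test $\partial_vu_{y,r}$ against $x_n^+$ and $x_n^-$ in $B_1$. The term $v_n\partial_nq$ is odd in $x_1$ and does not contribute. Up to a dimensional factor and errors $o(E|v|)$, the two products are
$$\lambda_+v_n+c_0\lambda_-Ev_1\qquad\text{and}\qquad\lambda_-v_n-c_0\lambda_+Ev_1 .$$
Both are bounded by $CN_{y,r}(v)/r$. Solving for $v_n$ and $Ev_1$, and using $E\le1$, we get
$$|v_1|+|v_n|\le\frac{CN_{y,r}(v)}{rE}+o(|v|). \tag{4.6}$$

For $v\in T(y)$ the right-hand side is $o(|v|)$, by (4.4) and Proposition 4.2(1). Hence $T(y)^\perp$ approaches the plane spanned by $\mathbf e_1$ and $\mathbf e_n$. Then (4.6) gives
$$|v|\le Cr^{-1-\tau}N_{y,r}(v)\qquad\text{for }v\in T(y)^\perp .$$
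As the sequence was arbitrary, this holds for all small $r\in D$, uniformly in $y$. Splitting a unit vector along $T(y)\oplus T(y)^\perp$ and using (4.4), we obtain (4.5).

**Step 3.** *Near $y_0$, the set $\Gamma_0$ is contained in a $C^{1,\alpha}$ manifold of dimension $n-2$.*

Let $\rho=|z-y|>0$, $v=(z-y)/\rho$ and $w=u(z+\cdot)-u(y+\cdot)$. Since $y$ and $z$ are branch points, $w=O(|x|^2)$. Moreover, $w(r\,\cdot)\in\mathcal J_\eta$ for $r\le r_0$, and $\|w\|_{r_0}\le C\rho$. Corollary 3.3 gives $\|w\|_r\le C\rho r^\mu$.

For $\rho\le r\le r_0/4$, the gradient bound in (2.1) for $\partial_vu$ gives
$$\|\rho^{-1}w-\partial_vu(y+\cdot)\|_r\le C\rho\,\|\nabla\partial_vu(y+\cdot)\|_{2r}\le C\frac\rho r\,N_{y,4r}(v).$$
Thus $N_{y,r}(v)\le Cr^\mu+C(\rho/r)N_{y,4r}(v)$. If $L$ is a large constant, the quantity
$$M=\sup\{r^{-\mu}N_{y,r}(v):L\rho\le r\le r_0\}$$
therefore satisfies $M\le C+M/2$. Applying (4.5) with $r=L\rho$, we find
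$$\operatorname{dist}(z-y,T(y))\le C|z-y|^{1+\alpha}. \tag{4.7}$$

For a unit vector $v\in T(z)$ we have $N_{y,\rho}(v)\le CN_{z,2\rho}(v)\le C\rho^\mu$. So (4.5) also gives
$$\operatorname{dist}(v,T(y))\le C|z-y|^\alpha. \tag{4.8}$$

Since $u_{y_0,r}\to h$, (4.4) implies $T(y_0)\perp\mathbf e_n$. Center the coordinates at $y_0$, and choose them so that $T(y_0)$ is the $x''$-space. Then (4.7) and (4.8) are the compatibility conditions of Whitney's extension theorem [St, Chapter VI]. Hence, near the origin,
$$\Gamma_0\subset\{x_1=\gamma(x''),\ x_n=\tilde\gamma(x'')\},\qquad\gamma,\tilde\gamma\in C^{1,\alpha},\qquad\gamma(0)=0,\quad\nabla\gamma(0)=0. \tag{4.9}$$
For $n=2$, (4.7) says that $y_0$ is isolated in $\Gamma_0$.

**Step 4.** *The free boundary bifurcates.*

Let $U'$ be a small cylinder around $0\in\mathbb R^{n-1}$, with axis $\mathbf e_1$, which the graph of $\gamma$ divides into two connected sides. The sets
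$$A=\{x':F^-(x')<F^+(x')\},\qquad A_*=\{x':(x',F^+(x'))\in\Gamma_*\}$$
are open and disjoint in $U'$. The complement of their union is the projection of $\Gamma_0$. We claim that both accumulate at the origin.

Consider $V=u^+/\lambda_++u^-/\lambda_-$. Kato's inequality gives $\Delta V\ge\chi_{\{u\ne0\}}$. If $A$ misses a neighborhood of $0$, then $\{u=0\}$ is a null set near $y_0$, and $\Delta V\ge1$ there. If $A_*$ misses a neighborhood of $0$, then $\nabla u=0$ on $\{u=0\}$ near $y_0$. In that case $u^\pm\in C^{1,1}$ and $\Delta V=\chi_{\{u\neq0\}}\le1$.

On the other hand, in the coordinates of (4.2),
$$\frac{V_{y_0,r}-x_n^2/2}{E(y_0,r)}\longrightarrow c_0\Big(\frac{\lambda_-}{\lambda_+}x_n^++\frac{\lambda_+}{\lambda_-}x_n^-\Big)x_1\qquad\text{in }L^1_{\rm loc}.$$
The Laplacian of the limit is a positive multiple of $x_1\,\mathcal H^{n-1}|_{\{x_n=0\}}$, which takes both signs. This excludes both cases and proves the claim.

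By (4.9), each side of the graph of $\gamma$ lies in $A\cup A_*$. Being connected, it lies in only one of these sets. By the claim, one side lies in $A$ and the other in $A_*$. A point of the graph is then a limit of points of both sets, so it belongs to neither. It is therefore the projection of a branch point.

After reversing $x_1$ if necessary, this proves the properties in Definition 1.1 for the chosen $\alpha$. All branch points near $y_0$ are nondegenerate, so we can repeat the argument at each of them with any $\alpha<1$. ∎

## 5. Properties of the linearized problem

In Sections 5 and 6 we fix $g\in C^\infty(\partial\Omega)$ such that
$$0\text{ is a regular value of }g,\qquad\mathcal H^{n-2}(\Sigma(u_g))=0, \tag{5.1}$$
and we write $u=u_g$.

Since $u\in C^1(\overline\Omega)$, the set $Z=\{u=0,\ \nabla u=0\}$ is compact in $\Omega$. By (2.3), $\Sigma$ is also compact, and by (5.1) it has zero capacity [EG]. So there are Lipschitz functions $0\le\zeta_k\le1$ that vanish near $\Sigma$, equal $1$ outside its $1/k$-neighborhood, and satisfy $\|\nabla\zeta_k\|_{L^2}\to0$.

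### 5.1. Linearization

Set $\kappa=(\lambda_++\lambda_-)/|\nabla u|$ on $\Gamma_*$, and
$$\mathfrak a(\varphi,\zeta)=\int_\Omega\nabla\varphi\cdot\nabla\zeta+\int_{\Gamma_*}\kappa\,\varphi\zeta\,d\mathcal H^{n-1}.$$
Let $\mathcal V_0$ be the space of functions in $H^1_0(\Omega)$ that vanish near $Z$, and let $\mathcal V$ be its closure in the norm defined by $\mathfrak a$. Outside any neighborhood of $Z$, $\kappa$ is bounded and the trace inequality holds on $\Gamma_*$. Hence $C_c^\infty(\Omega\setminus Z)$ is dense in $\mathcal V$.

A *Jacobi field* in an open set $O\subset\Omega$ is a function $\varphi\in H^1_{\rm loc}(O)$ such that:

- $\chi\varphi\in\mathcal V$ for all $\chi\in C_c^\infty(O)$;
- $\mathfrak a(\varphi,\zeta)=0$ for all $\zeta\in\mathcal V$ with compact support in $O$.

**Lemma 5.1.** *Let $u_j,\tilde u_j$ be solutions in $O$ that converge locally uniformly to $u$. Suppose that $w_j=(u_j-\tilde u_j)/t_j$ is bounded in $L^\infty(O)$. Then a subsequence of $w_j$ converges in $L^2(O)$ to a Jacobi field.*

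*Proof.* By (2.1), a subsequence converges to a bounded function $\varphi$, in $L^2(O)$ and weakly in $H^1_{\rm loc}$. The function $|\varphi|$ is subharmonic.

**Step 1: the equation outside $Z$.** In $\{u\ne0\}$ the function $\varphi$ is harmonic. Near a point of $\Gamma_*$, set $u_j^s=su_j+(1-s)\tilde u_j$. The zero sets of these functions are $C^1$ graphs converging to $\Gamma_*$. For test functions $\zeta$ supported near the point,
$$\int\zeta\,\Delta w_j=(\lambda_++\lambda_-)\int_0^1\!\!\int_{\{u_j^s=0\}}\frac{\zeta\,w_j}{|\nabla u_j^s|}\,d\mathcal H^{n-1}ds .$$
In particular $|\Delta w_j|(B_r(x))\le Cr^{n-1}$, so the $w_j$ are locally uniformly Hölder continuous there. Passing to the limit, we see that $\varphi$ is continuous in $O\setminus Z$, and that $\mathfrak a(\varphi,\zeta)=0$ for every $\zeta\in\mathcal V_0$ with compact support in $O$.

**Step 2: $\varphi$ tends to zero at every $y\in O\cap Z\setminus\Sigma$.** There are three cases.

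- If $y$ is interior to $\{u=0\}$, then $u_j=\tilde u_j=0$ near $y$ for large $j$, by (2.2).
- If $y$ is a regular one-phase point, then by the previous case $\varphi$ vanishes on a fixed fraction of every small ball around $y$. The mean value inequality for $|\varphi|$ gives $\sup_{B_r(y)}|\varphi|\le(1-c)\sup_{B_{3r}(y)}|\varphi|$.
- If $y\in\Gamma_0$, then in the coordinates of Lemma 2.2 we have $\varphi(y+r\,\cdot)\in\mathcal J_\eta$ for all small $r$. Lemma 3.2(2) gives $\|\varphi(y+\cdot)\|_r\to0$, and $|\varphi|$ is subharmonic.

**Step 3: conclusion.** By Step 2, the functions
$$\varphi_k=\zeta_k\operatorname{sign}(\varphi)\,(|\varphi|-1/k)^+$$
vanish near $O\cap Z$. They converge to $\varphi$ in $H^1_{\rm loc}$ and pointwise on $\Gamma_*$, and $0\le\varphi\varphi_k\le\varphi^2$.

Let $\chi\in C_c^\infty(O)$. Testing the equation of Step 1 with $\chi^2\varphi_k$ and using Fatou's lemma, we get $\int_{\Gamma_*}\kappa\chi^2\varphi^2<\infty$. By dominated convergence, $\chi\varphi_k\to\chi\varphi$ in the norm of $\mathcal V$. The equation then extends by density to all $\zeta\in\mathcal V$ with compact support in $O$. ∎

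Let $\mathcal X$ be the space of functions in $C^\infty(\partial\Omega)$ supported in $\{g\ne0\}$. Given $\psi\in\mathcal X$, choose a smooth extension $\Psi$ supported in $\{x\in\overline\Omega:u(x)\ne0\}$. By the Riesz representation theorem, there is a unique $\varphi_\psi\in\Psi+\mathcal V$ with $\mathfrak a(\varphi_\psi,\cdot)=0$ on $\mathcal V$. It depends linearly on $\psi$ and does not depend on the extension.

**Lemma 5.2.** *Let $g_j\in C^\infty(\partial\Omega)$ converge uniformly to $g$, let $t_j\to0^+$, and let $\psi_j\to\psi$ in a finite-dimensional subspace of $\mathcal X$. Then*
$$w_j=\frac{u_{g_j+t_j\psi_j}-u_{g_j}}{t_j}\longrightarrow\varphi_\psi\qquad\text{in }L^2(\Omega).$$

*Proof.* The functions $w_j$ are bounded, by comparison. Choose the extensions $\Psi_j$ linearly in $\psi_j$. For large $j$ we have $\Delta w_j=0$ on the support of $\Psi_j$. Hence
$$\int\nabla w_j\cdot\nabla(w_j-\Psi_j)=-\int w_j\Delta w_j\le0,$$
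and $w_j$ is bounded in $H^1(\Omega)$. By Lemma 5.1, every subsequential limit $\varphi$ is a Jacobi field in $\Omega$, with $\varphi-\Psi\in H^1_0(\Omega)$.

If $\chi\in C_c^\infty(\Omega)$ equals $1$ near $Z$, then $\chi\varphi\in\mathcal V$ and $(1-\chi)\varphi-\Psi\in\mathcal V_0$. So $\varphi\in\Psi+\mathcal V$. By density, $\mathfrak a(\varphi,\cdot)=0$ on $\mathcal V$, and thus $\varphi=\varphi_\psi$. ∎

### 5.2. Runge approximation

The next result is a two-phase elliptic counterpart of the Runge theorem in [CF], and it is proved by the same duality method.

**Proposition 5.3.** *Let $y_0\in\Gamma_0(u)$, and let $r>0$ be small. Then every Jacobi field $\varphi$ in $B_{3r}(y_0)$ is a limit in $L^2(B_r(y_0))$ of functions $\varphi_\psi$ with $\psi\in\mathcal X$.*

*Proof.* Use the coordinates of Lemma 2.2, centered at $y_0$, and set
$$K=\{|x'|\le r,\ |x_n|\le r\},\qquad Q=\{|x'|<2r,\ |x_n|<2r\}\Subset B_{3r}.$$
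For small $r$ we have $|F^\pm|<r/2$ on $\{|x'|<2r\}$. Hence the two sets $\{\pm u>0\}\cap(Q\setminus K)$ are connected.

Let $f\in L^2(B_r)$ be orthogonal to all the functions $\varphi_\psi$. We must show that $\int f\varphi=0$. Let $z\in\mathcal V$ satisfy $\mathfrak a(z,\zeta)=\int f\zeta$ for all $\zeta\in\mathcal V$. Then $z$ is harmonic in $\{u\ne0\}\setminus K$. It is smooth up to $\partial\Omega\cap\{g\ne0\}$ and vanishes there.

For $\psi\in\mathcal X$, take the extension $\Psi$ supported outside $K$. Then
$$0=\int f(\varphi_\psi-\Psi)=\mathfrak a(z,\varphi_\psi-\Psi)=-\mathfrak a(z,\Psi)=-\int_{\partial\Omega}\psi\,\partial_{\nu_\Omega}z .$$
So $z$ has zero Cauchy data on $\partial\Omega\cap\{g\ne0\}$.

Let $G$ be the component of $\{u>0\}\setminus K$ that contains $\{u>0\}\cap(Q\setminus K)$. The set $G\cup(\{u>0\}\cap K)$ is open and closed in $\{u>0\}$, so $u$ vanishes on the part of its boundary that lies in $\Omega$. By the maximum principle, $\overline G$ contains a point of $\partial\Omega$ at which $g>0$. Unique continuation from a neighborhood of that point gives $z=0$ in $G$.

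The same argument applies to the negative phase. Also, $z=0$ a.e. on $\{u=0\}$, because $z\in\mathcal V$. Therefore $z=0$ in $Q\setminus K$.

Finally, take $\chi\in C_c^\infty(Q)$ equal to $1$ near $K$. Then
$$\int f\varphi=\mathfrak a(z,\chi\varphi)=\mathfrak a(\chi z,\varphi)=0 .\qquad∎$$

## 6. Transversal perturbations

**Definition 6.1.** A subspace $X\subset\mathcal X$ of dimension $2n$ is *transversal at $y_0$ at scale $r$* if
$$\|\varphi_\psi(y_0+\cdot)\|_{r/2}>2^{-9/4}\,\|\varphi_\psi(y_0+\cdot)\|_r\qquad\text{for all }\psi\in X\setminus\{0\}. \tag{6.1}$$

### 6.1. Construction

**Proposition 6.2.** *For every $y_0\in\Gamma_0(u)$ and every small $r$, there is a subspace that is transversal at $y_0$ at scale $r$.*

*Proof.* Use the coordinates of Lemma 2.2, centered at $y_0$. Fix $p\in H_1\oplus H_2$. Let $u^{r,t}$ be the solution in $B_3$ with boundary values $u_{0,r}+tp$, and set
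$$w^{r,t}=\frac{u^{r,t}-u_{0,r}}t .$$
These functions are uniformly bounded, by comparison.

We claim that $w^{r,t}\to p$ in $L^2(B_3)$ as $(r,t)\to(0,0)$. By Lemma 3.1, every subsequential limit is bounded and split harmonic. For each $\delta>0$, the function $w^{r,t}$ is eventually harmonic in $B_3\cap\{|x_n|>\delta\}$, and it equals $p$ on $\partial B_3$. So the limit takes the values $p$ continuously on both open hemispheres. By uniqueness for the Dirichlet problem in each half-ball, it equals $p$.

Now fix a small $r$, and let $t\to0$ along a sequence. Lemma 5.1 gives a Jacobi field in $B_{3r}$ whose dilation to $B_3$ is close to $p$. By Proposition 5.3, there is $\psi\in\mathcal X$ such that $\|\varphi_\psi(r\,\cdot)-p\|_1\le\varepsilon(r)$, where $\varepsilon(r)\to0$ as $r\to0$.

Apply this to each element of a basis of $H_1\oplus H_2$, which has dimension $2n$. By (3.1), $\|p\|_{1/2}\ge2^{-2}\|p\|_1$ on this space. Hence, for small $r$, every nontrivial linear combination of the resulting functions $\psi$ satisfies (6.1). In particular these functions are linearly independent, and their span is transversal. ∎

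### 6.2. Cleaning

**Proposition 6.3.** *For each $y_0\in\Gamma_0(u)$ there are a subspace $X\subset\mathcal X$ of dimension $2n$ and constants $\delta,C>0$ with the following property.*

*For $i=1,2$, let $g_i\in C^\infty(\partial\Omega)$ satisfy $\|g_i-g\|_\infty<\delta$. Suppose that $u_{g_i}$ has a degenerate branch point $y_i\in B_\delta(y_0)$ with direction $\nu_i$. Then*
$$\|\psi\|_\infty\le C\big(|y_1-y_2|+|\nu_1-\nu_2|+\|g_1-g_2-\psi\|_\infty\big)\qquad\text{for all }\psi\in X. \tag{6.2}$$

*Proof.* Take $\eta=\eta(9/4)$ from Lemma 3.2, and let $r_0$ be given by Lemma 2.2 for $\eta/2$. Fix a small $r\le r_0$ and a subspace $X$ that is transversal at $y_0$ at scale $r$.

Suppose that no $\delta$ and $C$ work. Omitting the index, we then have sequences with $g_i\to g$ uniformly, $y_i\to y_0$, $t=\|\psi\|_\infty>0$, and
$$|y_1-y_2|+|\nu_1-\nu_2|+\|g_1-g_2-\psi\|_\infty=o(t). \tag{6.3}$$
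In particular $t\to0$. We may assume that $\psi/t\to\psi_*\in X\setminus\{0\}$.

Choose rotations $R$ with $R\nu_1=\nu_2$ and $|R-\mathrm{Id}|\le C|\nu_1-\nu_2|$, and set
$$w(x)=u_{g_1}(y_1+x)-u_{g_2}(y_2+Rx).$$
Both terms are solutions. Far enough along the sequence, Lemma 2.2 gives $w(s\,\cdot)\in\mathcal J_\eta$ for all $s\le r$.

Since $h_{\nu_2}(Rx)=h_{\nu_1}(x)$, the degeneracy condition (1.2) gives $\|w\|_s=O(s^{5/2})$. By Corollary 3.3,
$$\|w\|_{r/2}\le2^{-9/4}\|w\|_r. \tag{6.4}$$

On the other hand, (6.3), the comparison principle and the interior gradient bound give
$$w=(u_{g_2+\psi}-u_{g_2})(y_1+\cdot)+o(t)\qquad\text{uniformly in }B_r.$$
By Lemma 5.2, $w/t\to\varphi_{\psi_*}(y_0+\cdot)$ in $L^2(B_r)$. Passing to the limit in (6.4) contradicts (6.1). ∎

## 7. Proof of Theorem 1.2

We will use the following observation. Suppose that $0$ is a regular value of $g$ and that $g_j\to g$ in $C^2(\partial\Omega)$. Then $u_{g_j}\to u_g$ in $C^1(\overline\Omega)$, so branch points of $u_{g_j}$ stay away from $\partial\Omega$. By (2.2), they can accumulate only on $\Gamma_0(u_g)$. In particular, $\Gamma_0(u_g)$ is compact.

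**Proposition 7.1.** *Let $g$ satisfy (5.1), with $\Gamma_0(u_g)\neq\emptyset$. There are a subspace $Y\subset\mathcal X$ of finite dimension $d\ge2n$ and a ball $B\subset Y$ around $0$ such that*
$$S=\{\psi\in B:\ u_{g+\psi}\text{ has a degenerate branch point}\}$$
*has finite $\mathcal H^{d-1}$ measure.*

*Proof.* Cover $\Gamma_0(u_g)$ by finitely many of the balls given by Proposition 6.3. Let $X_1,\dots,X_m$ be the corresponding subspaces, and set $Y=X_1+\dots+X_m$. If $B$ is small, all branch points of $u_{g+\psi}$ with $\psi\in B$ lie in these balls.

Let $S_i\subset S$ consist of those $\psi$ for which a degenerate point $y$ lies in the $i$-th ball, and denote its direction by $\nu$. Write $Y=X_i\oplus X_i'$, and correspondingly $\psi=\psi^0+\psi'$.

Given two elements $\psi_1,\psi_2\in S_i$, apply (6.2) to $g+\psi_1$ and $g+\psi_2$, with the element $\psi_1^0-\psi_2^0$ of $X_i$. This shows that the map
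$$(y,\nu,\psi')\longmapsto\psi$$
is well defined and Lipschitz. Its image is $S_i$. Its domain is a bounded subset of $\mathbb R^n\times\mathbb S^{n-1}\times X_i'$, a manifold of dimension
$$n+(n-1)+(d-2n)=d-1.$$
Hence $\mathcal H^{d-1}(S_i)<\infty$ for each $i$. ∎

*Proof of Theorem 1.2.* Let $\mathcal G$ be the set of $g\in C^\infty(\partial\Omega)$ such that $0$ is a regular value of $g$ and all branch points of $u_g$ are nondegenerate. For such $g$, the set $\Gamma_0(u_g)$ is compact, and its points are simple by Theorem 1.4.

The set $\mathcal G$ is open, by the observation above and Proposition 4.2(1).

To prove density, fix any $g\in C^\infty(\partial\Omega)$. By Sard's theorem and Lemma 2.3, there are arbitrarily small $t$ such that $g+t$ satisfies (5.1). If $u_{g+t}$ has no branch points, then $g+t\in\mathcal G$. Otherwise, Proposition 7.1 gives $g+t+\psi\in\mathcal G$ for almost every small $\psi$ in a finite-dimensional space of smooth functions. ∎

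*Proof of Corollary 1.3.* Let $\mathcal G'$ be the set of $g$ such that $0$ is a regular value of $g$ and $\Sigma(u_g)=\emptyset$. For $n\le4$ it is dense, by Sard's theorem and Lemma 2.3.

It is also open. Indeed, suppose that $g_j\to g\in\mathcal G'$ and that $y_j\in\Sigma(u_{g_j})$ converge to $y$. Then $y\in\Omega$ is a free boundary point of $u_g$ with $\nabla u_g(y)=0$. By (2.3) it is not a branch point, so it is a regular one-phase point. By (2.2), the solutions $u_{g_j}$ have a sign near $y$. Regular points of the obstacle problem are stable under uniform convergence [Caf], so $y_j$ is regular for large $j$, a contradiction.

The open dense set $\mathcal G\cap\mathcal G'$ has the required properties. ∎

**Remark 7.2.** Branch points occur for an open set of data. Let $\Omega=B_1$, and let $g$ be $C^1$-close to $\varepsilon x_n$, with $\varepsilon>0$ small. The maximum principle argument behind (2.2) shows that $u_g\ge0$ near the closed upper half of the $x_n$-axis, and $u_g\le0$ near the closed lower half. So the axis does not meet $\Gamma_*$.

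If $\Gamma_0$ were empty, the closure of $\Gamma_*$ would be a compact hypersurface with boundary $\{g=0\}$. This is impossible, because $\{g=0\}$ links the axis once.

## References

[Caf] L. A. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998), 383–402.

[CF] G. Colombo and A. Figalli, *The generic structure of the singular set in the Stefan problem*, arXiv preprint, October 2026.

[DSV] G. De Philippis, L. Spolaor and B. Velichkov, *Regularity of the free boundary for the two-phase Bernoulli problem*, Invent. Math. 225 (2021), 347–394.

[EG] L. C. Evans and R. F. Gariepy, *Measure theory and fine properties of functions*, revised ed., CRC Press, 2015.

[FSV] L. Ferreri, L. Spolaor and B. Velichkov, *Fine structure of the two-phase Bernoulli free boundaries in 2D*, arXiv:2604.23843.

[FRS] A. Figalli, X. Ros-Oton and J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020), 181–292.

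[H] Y. Hu, *Generic regularity for the classical obstacle problem in dimension six*, arXiv:2612.20733.

[K] S. Kim, *Generic regularity for the classical obstacle problem in dimension five*, arXiv:2611.39276.

[PSU] A. Petrosyan, H. Shahgholian and N. Uraltseva, *Regularity of free boundaries in obstacle-type problems*, Grad. Stud. Math. 136, AMS, 2012.

[SY] O. Savin and H. Yu, *Free boundary regularity in the triple membrane problem*, arXiv:2002.10628.

[Sch] D. G. Schaeffer, *An example of generic regularity for a non-linear elliptic equation*, Arch. Rational Mech. Anal. 57 (1974), 134–141.

[SUW1] H. Shahgholian, N. Uraltseva and G. S. Weiss, *Global solutions of an obstacle-problem-like equation with two phases*, Monatsh. Math. 142 (2004), 27–34.

[SUW2] H. Shahgholian, N. Uraltseva and G. S. Weiss, *The two-phase membrane problem: regularity of the free boundaries in higher dimensions*, Int. Math. Res. Not. (2007), rnm026.

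[SW] H. Shahgholian and G. S. Weiss, *The two-phase membrane problem: an intersection-comparison approach to the regularity at branch points*, Adv. Math. 205 (2006), 487–503.

[Si] L. Simon, *Isolated singularities of extrema of geometric variational problems*, Lecture Notes in Math. 1161, Springer, 1985, 206–277.

[St] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton University Press, 1970.

[Sz] G. Székelyhidi, *Nondegenerate neck pinches along the mean curvature flow*, arXiv:2603.11022.

[U] N. N. Uraltseva, *Two-phase obstacle problem*, J. Math. Sci. 106 (2001), 3073–3077.

[W] G. S. Weiss, *An obstacle-problem-like equation with two phases: pointwise regularity of the solution and an estimate of the Hausdorff dimension of the free boundary*, Interfaces Free Bound. 3 (2001), 121–128.
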